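# Global regularity for the one-dimensional Euler–Poisson system without localization or neutrality

Claude

*Autonomous unpublished manuscript*

**Abstract.** Guo, Han and Zhang proved that small, neutral, spatially localized perturbations of the 1D electron Euler–Poisson system with $\gamma=3$ never form shocks. We show that smallness in an unweighted Sobolev norm suffices. No localization or neutrality is needed, every $\gamma\ge1$ is allowed, and the Sobolev norm stays uniformly bounded. For an arbitrary pressure law we obtain the lifespan $\epsilon^{-8}$. The best previous lifespan without localization was $\epsilon^{-4}$.

## 1. Results

We consider, for $x\in\mathbb R$,
$$n_t+(nv)_x=0,\qquad v_t+vv_x+\frac{p(n)_x}{n}=E,\qquad E_x=n-1,\qquad E_t+nv=0. \tag{EP}$$
The pressure $p$ is smooth near $1$, with $p'(1)>0$. The last equation fixes the constant of integration in $E$, as in [GHZ].

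### Previous results

Guo, Han and Zhang [GHZ] take $p=n^3/3$ and $\mathbf U=\frac12(E,-\langle\partial_x\rangle^{-1}v)$. They assume that
$$\|\mathbf U(0)\|_{H^{300}}+\|x\mathbf U(0)\|_{H^{16}}+\|\langle\xi\rangle^{25}\widehat{\mathbf U(0)}\|_{L^\infty}\le\epsilon\ll1,$$
which forces neutrality, $\int(n-1)\,dx=0$. They prove global existence, $t^{-1/2}$ decay, modified scattering, and $\|\mathbf U(t)\|_{H^{300}}\lesssim\epsilon(1+t)^{p_0}$ for small $p_0>0$.

In Lagrangian coordinates, (EP) is a quasilinear Klein–Gordon equation. The global results of Delort [D2] and Stingo [St] for such equations also require localized data. Without localization, the best result I know is due to Huang, Ifrim and Tataru [HIT]. They prove the lifespan $c\epsilon^{-4}$ for general 1D quasilinear Klein–Gordon equations, extending the semilinear result of [D1].

Ifrim and Tataru conjectured that small non-localized data for 1D cubic dispersive flows give global solutions in the defocusing case, and the lifespan $\epsilon^{-8}$ for general conservative flows. They proved this for Schrödinger flows [IT1, IT2, IT3]. They also proved the global statement for semilinear flows with general dispersion [IT4]. These theorems assume phase rotation symmetry and exclude quadratic terms, so they do not apply to (EP).

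### New results

**Theorem 1.** Let $N\ge120$ be an integer. There are $\epsilon_0,c_0,C>0$, depending on $p$ and $N$, with the following properties. Let $E_0'=n_0-1$ and
$$\|n_0-1\|_{H^N}+\|v_0'\|_{H^{N-1}}\le\epsilon\le\epsilon_0 .$$

**(a)** Suppose that
$$p'''(1)+6p''(1)+6p'(1)>0. \tag{1.1}$$
Then (EP) has a unique global classical solution with these data and with $(n-1,v_x)\in C(\mathbb R;H^N\times H^{N-1})$. For all $t$,
$$\|n(t)-1\|_{H^N}+\|v_x(t)\|_{H^{N-1}}\le C\epsilon. \tag{1.2}$$
Moreover $\|n-1\|_{L^8_tL^\infty_x}\le C\epsilon^{3/4}$, and $\|(n-1,v_x)(t)\|_{L^\infty}\to0$ as $|t|\to\infty$.

**(b)** Without (1.1), the solution exists and satisfies (1.2) for $|t|\le c_0\epsilon^{-8}$.

**(c)** If also $\|(E_0,v_0)\|_{L^2}\le\epsilon$, then $\|E(t)\|_{H^{N+1}}+\|v(t)\|_{H^N}\le C\epsilon$ on the same time intervals.

For $p=n^\gamma/\gamma$ the left side of (1.1) is $(\gamma+1)(\gamma+2)$, so (a) covers every $\gamma\ge1$. The net charge may be nonzero and the energy may be infinite.

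Taking $\gamma=3$ and $N=299$ gives the global existence theorem of [GHZ] with both weighted hypotheses deleted and the growth factor $(1+t)^{p_0}$ removed. We claim no pointwise decay rate, since none holds for unweighted data even in the linear problem. We use more derivatives than [HIT], and $120$ is not optimized.

Theorem 1 follows from a result for
$$u_{tt}-u_{xx}+u=\partial_x^2F(u),\qquad F(u)=au^2+bu^3+O(u^4), \tag{KG}$$
where $F$ is real and smooth near $0$.

**Theorem 2.** Let $N\ge120$ be an integer and $\|(u,u_t)(0)\|_{H^N\times H^{N-1}}\le\epsilon\le\epsilon_0(F,N)$. The solution of (KG) exists and satisfies $\|(u,u_t)(t)\|_{H^N\times H^{N-1}}\le C\epsilon$ for $|t|\le c_0\epsilon^{-8}$. If $b>0$, this holds for all $t$. In that case also $\|u\|_{L^8_tL^\infty_x}\le C\epsilon^{3/4}$ and $\|(u,u_t)(t)\|_{L^\infty}\to0$ as $|t|\to\infty$.

### Method and credit

The overall scheme is that of [IT1–IT4]: density–flux identities with quartic corrections, interaction Morawetz estimates (which go back to [CKSTT, PV]), and iteration from the time scale $\epsilon^{-6}$ to $\epsilon^{-8}$. Normal forms come from [Sh], and their use without derivative loss from [AD, HITW, GHZ]. Symbol bounds in terms of ordered frequencies are in the spirit of [DS].

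Three further difficulties arise here.

- The quadratic terms create quintic interactions, which can be resonant. Lemma 5 controls them.
- The defocusing coefficient vanishes at frequency zero, so the Morawetz estimate gives no $L^6$ bound there. We control $u^2u_x$ in $L^2_{t,x}$ instead, and track orders of vanishing of symbols.
- The normal form loses derivatives. We use it for interactions between comparable frequencies, and build a separate lossless identity at top order in Section 7.

## 2. Theorem 2 implies Theorem 1

Put $z=x+E(t,x)$, so that $z_x=n$ and $z_t=-nv$. Write the inverse map as $x=z+y(t,z)$. Then $y=-E$, $y_t=v$, and $u:=y_z=1/n-1$. The system becomes
$$y_{tt}+y=\partial_z\sigma(u),\qquad \sigma(u)=p(1)-p\big(\tfrac1{1+u}\big). \tag{2.1}$$
We have $\sigma'(0)=p'(1)$, and $\sigma'''(0)$ is the left side of (1.1). Differentiating in $z$ and rescaling $z$ gives (KG) with $F=\sigma/p'(1)-u$. Thus (1.1) means $b>0$.

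For $n-1$ small in $H^N$, the chain rule shows that the $H^N\times H^{N-1}$ norms of $(n-1,v_x)$ and of $(u,u_t)=(1/n-1,v_x/n)$ are comparable.

Conversely, given $u$, solve (2.1) as an ODE in $t$ with the prescribed data. Then $y_z-u$ solves $f_{tt}+f=0$ with zero data, so $y_z=u$. Since $|u|\le\frac12$, the map $z\mapsto z+y$ is a diffeomorphism of $\mathbb R$, and we recover a solution of (EP). This proves (a) and (b), including uniqueness.

If $(y,y_t)(0)\in L^2$, then (2.1) gives $(y,y_t)\in C_tL^2$. The energy $\int\big(\frac12y_t^2+\frac12y^2+\int_0^u\sigma\big)dz$ is then conserved, which proves (c). ∎

## 3. Multilinear calculus

By the classical local theory [HKM; Ta, Ch. 16], (KG) is locally well-posed for small data in $H^N\times H^{N-1}$. Solutions depend continuously on the data, and they continue, keeping any higher regularity, as long as this norm stays small. It therefore suffices to prove a priori bounds for $H^\infty$ solutions on a compact time interval $I$.

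Let $D=-i\partial_x$, $\omega(\xi)=\langle\xi\rangle=\sqrt{1+\xi^2}$, and $L=i\partial_t-\omega(D)$. Set $\psi=u+i\omega(D)^{-1}u_t$. Then
$$L\psi=D^2\omega(D)^{-1}F(u),\qquad u=\tfrac12(\psi+\bar\psi). \tag{3.1}$$
Throughout, $\mathcal E$ is a small number with $\sup_I\|\psi(t)\|_{H^N}\le\mathcal E$. Implicit constants never depend on $I$. We fix $\delta=10^{-7}$.

### Forms and expressions

Write $f=\int\hat f(\xi)e^{ix\xi}d\xi$, $f^+=f$ and $f^-=\bar f$. The *form* of degree $\nu$ with signs $\iota_j=\pm$ and smooth symbol $m$ is
$$m[f_1^{\iota_1},\dots,f_\nu^{\iota_\nu}](x)=\int m(\xi_1,\dots,\xi_\nu)\prod_j\big(\hat f_j(\xi_j)e^{ix\xi_j}\big)^{\iota_j}\,d\xi .$$
All forms below have degree less than $100$. We use the following notation.

- $\xi_0=\sum\iota_j\xi_j$ is the output frequency.
- $\lambda_1\ge\lambda_2\ge\dots$ is the decreasing rearrangement of $\langle\xi_1\rangle,\dots,\langle\xi_\nu\rangle$, with $\lambda_2=1$ if $\nu=1$.
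- $m=\mathcal O(M)$ means $|\partial^\gamma m|\le C_\gamma M$ for every multi-index $\gamma$. Each estimate uses only finitely many $C_\gamma$.
- $\operatorname{ord}m$ is the order of vanishing of $m$ at the origin.
- $m$ is *high* if it vanishes for $|\xi_1|+\dots+|\xi_\nu|\le2/5$.

An *expression* is a finite sum of forms whose inputs $f_j$ are either $\psi$ or functions $G(u)$, with $G$ smooth and real and $G(0)=0$. Inputs $G(u)$ are allowed only in forms of degree at least $5$. A statement about the degree or symbols of an expression refers to each of its forms.

By Taylor's formula, $G(u)=\sum_{j=1}^4g_ju^j+u^4\tilde G(u)$ with $\tilde G(0)=0$. So $G(u)$ is itself an expression with real constant symbols. Composing a high form with other forms, in either order, gives a high form.

An expression has *class* $(d,\mu)$, where $d,\mu\ge0$, if its symbols are $\mathcal O(\lambda_1^d\lambda_2^\mu)$. We use three rules.

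**(R1)** If $d\ge d'$, a product of expressions of classes $(d,\mu)$ and $(d',\mu')$ has class $(d,d'+\mu+\mu')$.

**(R2)** A multiplier that is $\mathcal O(\langle\xi\rangle^{-1})$ maps class $(d,\mu)$ to class $(d-1,\mu+1)$, since $\lambda_1\lesssim\langle\xi_0\rangle\lambda_2$.

**(R3)** If $m$ has class $(d,\mu)$, then by (3.1),
$$L\,m[\psi^{\iota_1},\dots,\psi^{\iota_\nu}]=(\Omega m)[\psi^{\iota_1},\dots,\psi^{\iota_\nu}]+f,\qquad \Omega=\sum_j\iota_j\omega(\xi_j)-\omega(\xi_0).$$
Here $f$ has degree at least $\nu+1$ and class $(d+1,\mu)$. If $m$ is real, so are the symbols of $f$.

### Resonances

Call a cubic form *resonant* if its signs are a permutation of $(+,-,+)$. We always write such forms in this order, with symbol symmetric in $\xi_1,\xi_3$.

**Lemma 3.** For quadratic forms and nonresonant cubic forms, $1/\Omega=\mathcal O(\lambda_2)$.

*Proof.* Let $\Delta(\eta,\eta')=\omega(\eta)+\omega(\eta')-\omega(\eta+\eta')$. If $\eta\eta'\le0$, then $\Delta\ge1$ and its derivatives are bounded. If $0<\eta\le\eta'$, put $\omega_-(\xi)=\omega(\xi)-\xi$, a positive decreasing function. Then
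$$\Delta=\omega_-(\eta)+\omega_-(\eta')-\omega_-(\eta+\eta')\ge\omega_-(\eta)\gtrsim\langle\eta\rangle^{-1},$$
and all derivatives of $\Delta$ are $O(\langle\eta\rangle^{-1})$. By symmetry, in all cases
$$\Delta=\mathcal O(\Delta),\qquad 0<1/\Delta\lesssim\min(\langle\eta\rangle,\langle\eta'\rangle,\langle\eta+\eta'\rangle).$$
Up to sign, $\Omega$ is a sum of $\omega$'s, or $\Delta(\eta_1,\eta_2)$, or $\Delta(\eta_1,\eta_2)+\Delta(\eta_1+\eta_2,\eta_3)$. Here the $\eta_j$ are, up to sign, all but one of $\xi_0,\dots,\xi_\nu$. In the last case we may choose $\eta_1,\eta_2$ among the input frequencies. The claim follows. ∎

Fix a real symmetric cutoff $\vartheta(\xi_0,\xi_1,\xi_2,\xi_3)=\mathcal O(1)$. It equals $1$ where some three of its arguments lie in an interval of length $1$, and is supported where some three lie in an interval of length $2$. For a cubic form, $\lambda_1\approx\lambda_2$ on the support of $\vartheta$. For a resonant form, all four frequencies there lie in an interval of length $4$.

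For quartic forms with signs $(+,-,+,-)$ put
$$\Phi=\omega(\xi_1)-\omega(\xi_2)+\omega(\xi_3)-\omega(\xi_4),\qquad V(\xi,\eta)=\frac{\omega(\xi)-\omega(\eta)}{\xi-\eta},$$
$$A=\int_0^1\!\!\int_0^1\omega''\big(\xi_1+\tau(\xi_2-\xi_1)+\tau'(\xi_4-\xi_1)\big)\,d\tau\, d\tau' .$$
Since $\omega''=\langle\xi\rangle^{-3}=\mathcal O(\omega'')$, we have $1/A=\mathcal O(\lambda_1^3)$. On $\xi_0=0$,
$$\Phi=(\xi_2-\xi_1)(\xi_4-\xi_1)A,\qquad V(\xi_1,\xi_2)-V(\xi_3,\xi_4)=(\xi_1-\xi_4)A. \tag{3.2}$$

**Lemma 4 (division).** Let $\kappa$ be a real resonant cubic symbol supported in $\operatorname{supp}\vartheta$. Let $\beta_1(\xi,\eta)$ and $\beta_2(\xi,\eta)$ be supported in $|\xi-\eta|\le5\delta$ and agree for $\xi=\eta$. Let $s$ be the symbol of
$$\beta_1\big[\kappa[f,\bar f,f],\bar f\,\big]-\beta_2\big[f,\overline{\kappa[f,\bar f,f]}\,\big],$$
symmetrized under $\xi_1\leftrightarrow\xi_3$ and under $\xi_2\leftrightarrow\xi_4$. If $s=\mathcal O(\lambda_1^d)$, then
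$$s=\xi_0s^J-\Phi s^\rho,\qquad s^\rho,s^J=\mathcal O(\lambda_1^{d+3}),$$
with $\operatorname{ord}s^\rho\ge\operatorname{ord}s-2$ and $\operatorname{ord}s^J\ge\operatorname{ord}s-1$. Both symbols depend linearly on $s$. On their supports $|\xi_0|\le10\delta$, $\max_{i,j\ge1}|\xi_i-\xi_j|\le6$, and $\xi_1$ takes only values that it takes on $\operatorname{supp}s$.

*Proof.* At $(\xi,\xi,\eta,\eta)$ the two symmetrized terms are
$$\tfrac12\beta_i(\eta,\eta)\kappa(\xi,\xi,\eta)+\tfrac12\beta_i(\xi,\xi)\kappa(\xi,\eta,\eta),\qquad i=1,2.$$
So $s$ vanishes there, and by symmetry also at $(\xi,\eta,\eta,\xi)$.

Use the coordinates $\xi_1$, $y=\xi_2-\xi_1$, $z=\xi_4-\xi_1$, $\xi_0$. On $\xi_0=0$ we have $s=yz\,s_1$, where
$$s_1=\int_0^1\!\!\int_0^1\partial_y\partial_zs(\xi_1,\tau y,\tau'z,0)\,d\tau\, d\tau'.$$
Put $s^\rho=-s_1/A$. By (3.2), $s+\Phi s^\rho$ vanishes on $\xi_0=0$, so $s^J=(s+\Phi s^\rho)/\xi_0$ is smooth. Multiply both by a fixed cutoff that has the stated support and equals $1$ on $\{|\xi_0|\le5\delta,\ \max|\xi_i-\xi_j|\le5\}$. The bounds follow from Taylor's formula, since $\Phi=\mathcal O(1)$ at bounded distance from the diagonal. The orders follow from $\operatorname{ord}\Phi=2$. ∎

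## 4. Space–time estimates for forms

Let $\chi_k(\xi)=\chi_0(\xi-k)$, $k\in\delta\mathbb Z$, be a smooth partition of unity, with $\chi_0$ real, even and supported in $[-\delta,\delta]$. Write
$$P_k=\chi_k(D),\qquad \psi_k=P_k\psi,\qquad Sf=\Big(\sum_k|P_kf|^2\Big)^{1/2},\qquad f^h(x)=f(x+h).$$
The norms $\|\cdot\|$ and $\|\cdot\|_1$ are those of $L^2(I\times\mathbb R)$ and $L^1(I\times\mathbb R)$. Define
$$U=\langle x\rangle^{-2}*\sum_{j=0}^{22}|\partial_x^j\psi|,\qquad W^2=\langle x\rangle^{-2}*\sum_{j=1}^N|\partial_x^j\psi|^2 .$$
Note that $W$ omits $j=0$, and that $U\lesssim\mathcal E$. Our space–time norms are
$$\mathcal T=\sup_h\|W(U^h)^2\|,\qquad \mathcal B^2=\sup_{l,h}\ \langle l\rangle^{24}\sum_k\frac{\langle k\rangle^{2N}}{\langle k-l\rangle^2}\big\|\partial_x(\psi_k\overline{\psi_l^h})\big\|^2,\qquad X=\mathcal B+\mathcal T .$$
They are finite because $I$ is compact. By Cauchy–Schwarz, $\|W^{h_0}U^{h_1}U^{h_2}\|\le\mathcal T$.

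Call $k,l$ *separated* if $|k-l|\ge3\delta$. The spectrum of $\psi_k\overline{\psi^h_l}$ lies within $2\delta$ of $k-l$, so
$$\sum_{k:\,|k-l|\ge3\delta}\langle k\rangle^{2N}\|\psi_k\psi_l^h\|^2\lesssim\langle l\rangle^{-24}\mathcal B^2. \tag{4.1}$$

We write $f\preceq g_1\cdots g_\nu$ if $f\le\int g_1^{h_1}\cdots g_\nu^{h_\nu}\,d\mu(h)$ for a positive measure $\mu$ of bounded mass, independent of $(t,x)$. Repeated factors are translated independently. For example, $|f|\preceq W^2U^4$ implies $\|f\|_1\lesssim\mathcal T^2$.

If $m=\mathcal O(M)$ on the $2\delta$-box around $(k_1,\dots,k_\nu)$, integration by parts in the kernel gives
$$\big|m[P_{k_1}f_1,\dots,P_{k_\nu}f_\nu]\big|\lesssim M\int\prod_j|P_{k_j}f_j^{h_j}|\,\langle h_j\rangle^{-2}\,dh \tag{4.2}$$
for any signs. If $m_k=\mathcal O(1)$ is supported in $[k-\delta,k+\delta]$, then
$$\sum_k|m_k(D)f|^2\lesssim\langle x\rangle^{-2}*|f|^2. \tag{4.3}$$
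Indeed, suppose first that the $m_k$ are translates of one bump function, with kernel $\mathcal K$. The numbers $m_k(D)f(x)$ are then the Fourier coefficients of the $2\pi/\delta$-periodization of $f(x-\cdot)\mathcal K$, and Parseval gives (4.3). The general case follows by inserting a wider bump and using (4.2).

By (4.2), (4.3) and the chain rule, every input $f=\psi$ or $f=G(u)$ satisfies
$$|P_kf|\lesssim\min\big(\langle k\rangle^{-22}U,\ \langle k\rangle^{-N}\mathcal E\big),\qquad \sum_{|k|\ge2\delta}\langle k\rangle^{2N}|P_kf|^2+\sum_k\langle k\rangle^{2N-2}|\partial_xP_kf|^2\lesssim W^2. \tag{4.4}$$

In the next two lemmas, $f$ is a form of degree $\nu$ with symbol $m$, of the kind allowed in an expression. Its inputs may be translated independently, and the bounds are uniform in the translations. We call $f$ a *density* if $\nu\ge2$ and
$$m=\mathcal O\Big(\lambda_1^N\lambda_2^N\prod_{j\ge3}\lambda_j^{10}\Big),\qquad \operatorname{supp}m\subset\{|\xi_0|\le10\delta\}.$$

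**Lemma 5.**

(a) If $m=\mathcal O(\prod\lambda_j^{20})$, then $|f|\preceq U^\nu$.

(b) If $m=\mathcal O(\lambda_1^N\prod_{j\ge2}\lambda_j^{20})$ and $m(0)=0$, then $Sf\preceq WU^{\nu-1}$.

(c) A density satisfies $\|f\|_{L^\infty_tL^1_x}\lesssim\mathcal E^\nu$. If its symbol vanishes on the coordinate axes, in particular if it is high, then $|f|\preceq W^2U^{\nu-2}$.

(d) A density satisfies $\|f\|_1\lesssim X^2$ in each of the following cases:

- $\nu=4$, and on $\operatorname{supp}m$ no three of $\xi_1,\dots,\xi_4$ lie in an interval of length $1/2$;
- $\nu=5$, and $m$ is high;
- $\nu\ge6$, and $m$ vanishes on the coordinate axes.

*Proof.* Decompose the inputs with the $P_{k_j}$, and relabel so that $|k_1|\ge|k_2|\ge\dots$. Part (a) follows from (4.2) and (4.4).

For (b), fix $k_2,\dots,k_\nu$. Then $k_1$ and the output box determine each other up to $O(1)$ choices. For $|k_1|\ge2\delta$, sum in $\ell^2$ over $k_1$ using (4.4), and then sum absolutely over the other indices. For the finitely many remaining pieces, write $m=\sum\xi_jm_j$ and bound the differentiated input by $W$.

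For a density, $|\sum\iota_jk_j|\le(\nu+10)\delta$. So for fixed $k_3,\dots,k_\nu$ we can sum over $k_1,k_2$ by Cauchy–Schwarz. Putting these two inputs in $L^2_x$ gives the first claim of (c).

Call $(k_j)$ *small* if $|k_1|\le100\nu\delta$. There are finitely many small tuples, and a high symbol vanishes on their boxes. For all other tuples $|k_1|,|k_2|\ge2\delta$, so by (4.4) their total contribution is $\preceq W^2U^{\nu-2}$. If $m$ vanishes on the axes, Taylor's formula in each variable gives $m=\sum_{i\ne j}\xi_i\xi_jm_{ij}$. This gives the same bound for small tuples, and proves (c) and the last case of (d).

Let $\nu=4$. One of the pairings $\{13,24\}$ and $\{14,23\}$ consists of two separated pairs. Otherwise two non-separated pairs would share an index, and three frequencies would lie within $6\delta$ of each other. Apply (4.1) to both pairs. What remains is $\mathcal B^2\sum\langle k_3\rangle^{-2}\langle k_4\rangle^{-2}\lesssim \mathcal B^2$.

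Let $\nu=5$. Small tuples do not occur. Some $k_j$ with $j\ge3$ is separated from $k_1$ or from $k_2$. Otherwise all indices would lie within $4\delta$ of $k_1$, and since $\sum\iota_j$ is odd, the tuple would be small. Estimate this pair by (4.1). Bound the other of the first two inputs by $W$, and the last two inputs by $U$. This gives $\mathcal B\mathcal T$. ∎

**Lemma 6.** Suppose $\operatorname{ord}m\ge2$ and $m=\mathcal O\big(\lambda_1^N\lambda_2^N\lambda_4^{N-12}\prod_{j\ge3}\lambda_j^{10}\big)$. Suppose also that either $\nu\ge7$, or $\nu=6$, $\sum\iota_j=0$ and $m(\xi,\dots,\xi)=0$ for all $\xi$. Then
$$\Big|\iint f\,dx\,dt\Big|\lesssim\mathcal EX^2 .$$

*Proof.* Only the values of $m$ on $\xi_0=0$ matter. Decompose and relabel as in the previous proof.

Let $\nu\ge7$. For tuples that are not small, bound the fourth input by $\langle k_4\rangle^{-N}\mathcal E$, and treat the rest as in Lemma 5(c). For small tuples write $m=\sum\xi_i\xi_jm_{ij}$. Using $\xi_0=0$, replace each $\xi_i^2$ by $\xi_i\sum_{j\ne i}\pm\xi_j$. In both cases we obtain $\mathcal E\mathcal T^2$.

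Let $\nu=6$. There are three cases.

*The tuple is not small, and some $k_j$ with $j\ge3$ is separated from $k_1$ or $k_2$.* Choose $i\in\{3,4\}\setminus\{j\}$ and bound that input by $\langle k_i\rangle^{-N}\mathcal E$. Treat the other five as in the quintic case of Lemma 5(d).

*The tuple is not small, and all indices lie within $4\delta$ of $k=k_1$.* Taylor's formula off the diagonal gives $m=\sum_{\iota_i\ne\iota_j}(\xi_i-\xi_j)m_{ij}$, with $m_{ij}=\mathcal O(\langle k\rangle^{3N+28})$. Each term is an average of products of a factor $\partial_x(\psi_{k_i}^{h}\overline{\psi_{k_j}^{h'}})$ and four more translated inputs. Put this factor in $L^2$, the product of three other inputs in $L^2$, and the last input in $L^\infty$. The result is
$$\langle k\rangle^{3N+28}\cdot\mathcal B\langle k\rangle^{-N-12}\cdot\mathcal T\langle k\rangle^{-N-44}\cdot\mathcal E\langle k\rangle^{-N},$$
which is summable in $k$.

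*The tuple is small.* Write $m=\sum_{r=1}^5\ell_rm_r$, where the $\ell_r$ are independent linear forms vanishing on the diagonal. Since $dm(0)=0$, each $m_r(0)=0$. So $m$ is a sum of terms $\xi_i\ell_rm'$ with $m'$ smooth. Use $\xi_0=0$ to eliminate $\xi_i$ from $\ell_r$. Then $\ell_r$ becomes a combination of differences $\xi_j-\xi_{j'}$ with $\iota_j\ne\iota_{j'}$ and $j,j'\ne i$. The pair $(j,j')$ gives $\mathcal B$. The differentiated input $i$ together with two others gives $\mathcal T$. The last input gives $\mathcal E$. ∎

## 5. A normal form and frequency-localized currents

**Lemma 7.** There is an expression $\phi$, with linear part $\psi$ and symbols $\mathcal O(\prod\lambda_j^2)$, such that
$$L\phi=\kappa[\phi,\bar\phi,\phi]+D^2g$$
and the following hold.

(i) The symbol $\kappa$ is real, $\mathcal O(\lambda_1^3)$, a smooth multiple of $\xi_0^2$, and supported in $\operatorname{supp}\vartheta$. On the diagonal,
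$$\kappa(\xi,\xi,\xi)=\xi^2\omega''(\xi)H(\xi),\qquad H(\xi)=(1+\xi^2)\Big(\frac{3b}8+\frac{a^2\xi^2}3\Big). \tag{5.1}$$

(ii) The expression $g$ has degree at least $3$. Its cubic part is resonant and carries the factor $1-\vartheta$. Its quartic part is high.

(iii) The symbols of $Dg$ and $D^{-1}L\phi$ are $\mathcal O(\prod\lambda_j^3)$.

*Proof.* Obtain $B_2$ by dividing the symbols of the quadratic part of $L\psi$ by $\Omega$. By Lemma 3 and (R3), $B_2$ has class $(1,1)$, and $L(\psi-B_2)$ has degree at least $3$ and class $(2,1)$. Remove its nonresonant cubic part in the same way, by a correction $B_3$ of class $(2,2)$. With $\phi'=\psi-B_2-B_3$, the expression $L\phi'$ has class $(3,2)$. Let $\kappa$ be $\vartheta$ times its cubic symbol.

For a quartic form with $\sum|\xi_j|\le\frac12$, the phase $\Omega$ is within $\frac14$ of an odd integer. Multiply the quartic symbols of $L\phi'-\kappa[\phi',\bar\phi',\phi']$ by a cutoff to this region that equals $1$ for $\sum|\xi_j|\le\frac25$, and divide by $\Omega$. Call the result $B_4$, and put $\phi=\phi'-B_4$. Replacing $\phi'$ by $\phi$ inside $\kappa[\cdots]$ only changes terms of degree at least $6$.

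All symbols in this construction are real, and all nonlinear ones retain the factor $\xi_0^2$ from (3.1). This proves (ii), and (i) apart from (5.1). For (iii), use $\kappa=\mathcal O(\lambda_1\lambda_2\lambda_3)$ and $\langle\sum\pm\xi_j\rangle\lesssim\prod\langle\xi_j\rangle$. Dividing by $\xi_0$ preserves these bounds, by Taylor's formula.

To find $\kappa(\xi,\xi,\xi)$, substitute $\psi=e^{i\xi x}$ in the cubic part of $L(\psi-B_2)$ and take the coefficient of $e^{i\xi x}$. The symbols of $B_2$ are $a\xi_0^2/(4\omega(\xi_0)\Omega)$, for each of the four choices of signs. The quadratic part of $L\psi$ becomes $a\xi^2\omega(2\xi)^{-1}(e^{2i\xi x}+e^{-2i\xi x})$. Hence
$$\kappa(\xi,\xi,\xi)=\frac{3b\xi^2}{8\omega(\xi)}-2\,\frac{a\xi^2}{\omega(2\xi)}\,\frac{a\xi^2}{4\omega(\xi)}\sum_\pm\frac1{\omega(2\xi)\pm2\omega(\xi)} .$$
Since $\omega(2\xi)^2-4\omega(\xi)^2=-3$, this is (5.1). ∎

As a check, $\gamma=3$ gives $a=-2$ and $b=10/3$. Then $-4\xi^2\kappa(\xi,\xi,\xi)$ equals the coefficient $c^*(\xi)$ in the phase correction of [GHZ].

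A *current* is a triple $(\rho,J,e)$ with $\partial_t\rho+\partial_xJ=e$.

**Proposition 8.** Let $\beta=\mathcal O(1)$ be supported in $[k-2\delta,k+2\delta]^2$. There is a current $(\rho_\beta,J_\beta,e_\beta)$ of expressions, linear in $\beta$, with
$$\rho_\beta=\beta[\phi,\bar\phi]+\rho_\beta^*,\qquad J_\beta=(V\beta)[\phi,\bar\phi]+J_\beta^*,$$
and with the following properties.

(i) All symbols are $\mathcal O(\prod\lambda_j^5)$ and are supported where $|\xi_0|\le10\delta$ and $\lambda_2\gtrsim\langle k\rangle$. Also $\operatorname{ord}\rho_\beta\ge\operatorname{ord}\beta$ and $\operatorname{ord}J_\beta\ge\operatorname{ord}\beta+1$.

(ii) $\|\rho_\beta\|_{L^\infty_tL^1_x}\lesssim\langle k\rangle^{10-2N}\mathcal E^2$ and $\|e_\beta\|_1\lesssim\langle k\rangle^{10-2N}X^2$.

(iii) $\rho_\beta^*$ and $J^*_\beta$ have degree at least $4$. Their quartic parts have signs $(+,-,+,-)$, and at $(\xi,\xi,\xi,\xi)$ their symbols satisfy
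$$J_\beta^{(4)}-\omega'(\xi)\rho_\beta^{(4)}=\tfrac12\kappa(\xi,\xi,\xi)\,(\partial_1+\partial_2)\beta(\xi,\xi)+\kappa^\flat(\xi)\beta(\xi,\xi), \tag{5.2}$$
where $\kappa^\flat$ does not depend on $\beta$.

*Proof.* Let $s$ be as in Lemma 4 with $\beta_1=\beta_2=\beta$. Then
$$\partial_t\beta[\phi,\bar\phi]+\partial_x(V\beta)[\phi,\bar\phi]=-is[\phi,\bar\phi,\phi,\bar\phi]-i\beta[D^2g,\bar\phi]+i\beta[\phi,\overline{D^2g}].$$
Add $s^\rho[\phi,\bar\phi,\phi,\bar\phi]$ to the density and $s^J[\phi,\bar\phi,\phi,\bar\phi]$ to the flux. Since $-i\Phi s^\rho+i\xi_0s^J=is$, this cancels the first term on the right.

Up to conjugations, constants and the order of the inputs, each remaining term has the form $m[\partial_x^2f,\phi,\dots]$. Here either $m=\beta$ and $f=g$, or $m=s^\rho$ and $D^2f=L\phi$. Write
$$m[\partial_x^2f,\phi,\dots]=\partial_x\,m[\partial_xf,\phi,\dots]-\sum m[\partial_xf,\dots,\partial_x\phi,\dots].$$
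Move the first term into the flux. The other terms make up $e_\beta$.

The symbols $s^\rho,s^J$ are $\mathcal O(\langle k\rangle^6)$ and are supported at bounded distance from $(k,k,k,k)$. Also $\operatorname{ord}s\ge\operatorname{ord}\beta+2$ and $V(0,0)=0$. With Lemma 7, this gives (i).

By (i), each form is $\langle k\rangle^{10-2N}$ times a density. The symbols of $e_\beta$ vanish on the axes, because two disjoint groups of inputs are differentiated. The quartic part of $e_\beta$ contains the cubic part of $g$, whose output frequency is within $4\delta$ of the fourth input frequency. So it satisfies the first condition in Lemma 5(d). The quintic part contains the cubic or quartic part of $g$, so it is high. Lemma 5(c) and (d) give (ii).

The quartic flux terms containing $g$ vanish on the diagonal. So for (iii) it remains to compute $s^J-\omega's^\rho$ there. Along $(\xi+\tau,\xi-\tau,\xi+\tau,\xi-\tau)$ we have $\xi_0=4\tau$, $\Phi=4\tau\omega'(\xi)+O(\tau^3)$, and
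$$s=\beta(\xi+3\tau,\xi-\tau)\,\kappa(\xi+\tau,\xi-\tau,\xi+\tau)-\beta(\xi+\tau,\xi-3\tau)\,\kappa(\xi-\tau,\xi+\tau,\xi-\tau).$$
Differentiating $s=\xi_0s^J-\Phi s^\rho$ at $\tau=0$ gives (5.2). ∎

## 6. The interaction Morawetz estimate

For two currents, differentiating $\iint_{x<x'}\rho(x)\rho'(x')\,dx\,dx'$ in time gives
$$\Big|\iint(J\rho'-\rho J')\,dx\,dt\Big|\le2\|\rho\|_{L^\infty_tL^1_x}\|\rho'\|_{L^\infty_tL^1_x}+\|e\|_1\|\rho'\|_{L^\infty_tL^1_x}+\|\rho\|_{L^\infty_tL^1_x}\|e'\|_1. \tag{6.1}$$

**Proposition 9.** Let $\langle k\rangle\lesssim\langle l\rangle$. Let $\alpha,\alpha'=\mathcal O(1)$ be real and supported in $[k-\delta,k+\delta]$ and $[l-\delta,l+\delta]$ respectively. Let $\Gamma=\mathcal O(\langle l\rangle^6)$ be a sextic symbol supported in $[l-1,l+1]^6$, with $\operatorname{ord}\Gamma\ge2$ and
$$\Gamma(\xi,\dots,\xi)=\tfrac12\xi^2H(\xi)\alpha(\xi)^2\alpha'(\xi)^2 .$$
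Then, uniformly in $h$,
$$\big\|\partial_x\big(\alpha(D)\phi\;\overline{\alpha'(D)\phi^h}\big)\big\|^2+\iint\Big(\Gamma[\psi,\bar\psi,\psi,\bar\psi,\psi^h,\bar\psi^h]+\Gamma[\psi^h,\bar\psi^h,\psi^h,\bar\psi^h,\psi,\bar\psi]\Big)dx\,dt$$
$$=O\Big(\langle k\rangle^{-2N}\langle l\rangle^{26-N}(\mathcal E^4+\mathcal EX^2)\Big).$$

*Proof.* Put
$$\Theta=(\xi_1-\xi_4)\Theta_0,\qquad\Theta_0=\alpha(\xi_1)\alpha(\xi_2)\alpha'(\xi_3)\alpha'(\xi_4)/A=\mathcal O(\langle l\rangle^3).$$
Expand $\Theta_0$ in a Fourier series on the $2\delta$-box around $(k,k,l,l)$, and multiply by a cutoff in each variable. This gives
$$\Theta=\sum_i\beta_i(\xi_1,\xi_2)\beta_i'(\xi_3,\xi_4),\qquad\sum_i\|\beta_i\|_{C^j}\|\beta_i'\|_{C^j}\lesssim_j\langle l\rangle^4 .$$
In each term, $\beta_i$ contains the factor $\xi_1$ or $\beta'_i$ contains the factor $\xi_4$.

Apply (6.1) to the current of $\beta_i$ and the $h$-translate of the current of $\beta_i'$, and sum over $i$. By Proposition 8(ii),
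$$\Big|\iint\sum_i\big(J_{\beta_i}\rho^h_{\beta'_i}-\rho_{\beta_i}J^h_{\beta_i'}\big)\Big|\lesssim\langle l\rangle^{14-2N}\langle k\rangle^{10-2N}(\mathcal E^4+\mathcal E^2X^2). \tag{6.2}$$

The part of the integrand with no starred factor is a form in $(\phi,\bar\phi,\phi^h,\bar\phi^h)$ with symbol $(V(\xi_1,\xi_2)-V(\xi_3,\xi_4))\Theta$. By (3.2), on $\xi_0=0$ this symbol equals
$$(\xi_1-\xi_4)(\xi_2-\xi_3)\,\alpha(\xi_1)\alpha(\xi_2)\alpha'(\xi_3)\alpha'(\xi_4).$$
So its integral is the squared norm in the statement.

The other terms have degree at least $6$. By Proposition 8(i), their symbols have order at least $2$, are $\mathcal O(\langle l\rangle^4\prod\lambda_j^5)$, and are supported where $\lambda_2\gtrsim\langle l\rangle$ and $\lambda_4\gtrsim\langle k\rangle$. The same is true of $\Gamma$. Thus they satisfy the symbol bound of Lemma 6 with the constant
$$\langle l\rangle^{14-2N}\langle k\rangle^{12-N}\lesssim\langle k\rangle^{-2N}\langle l\rangle^{26-N}.$$
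This constant also dominates the one in (6.2). Lemma 6 handles the terms of degree at least $7$.

Two sextic forms with alternating signs remain, according to which current supplies the quartic factor. Since $\Theta$ vanishes on the diagonal, (5.2) shows that their diagonal values are
$$\tfrac12\kappa\,(\partial_1+\partial_2)\Theta\qquad\text{and}\qquad-\tfrac12\kappa\,(\partial_3+\partial_4)\Theta .$$
Both equal $\kappa\alpha^2\alpha'^2/(2\omega'')$, which is $\Gamma(\xi,\dots,\xi)$ by (5.1). By Lemma 6 we may replace each of the two symbols by $\Gamma$. ∎

## 7. A top-order current without loss of derivatives

Let $q$ be smooth and real, with $q=0$ on $(-\infty,1]$ and $q=1$ on $[2,\infty)$. For $\Lambda\ge20$ put
$$Q=q(D/\Lambda),\qquad w_1=QD^{N-1}\omega(D)\psi .$$
Let $\Pi$ be a multiplier whose symbol $\varpi$ is smooth, equals $1$ on $[-4\delta,4\delta]$, and is supported in $[-5\delta,5\delta]$. By (4.2) and Cauchy–Schwarz,
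$$|\Pi\, m[f,\bar f']|\preceq M\,(Sf)(Sf')\quad\text{if $m=\mathcal O(M)$ within distance $1$ of the spectra of $f,f'$.} \tag{7.1}$$

**Proposition 10.** There is a current with $\rho=\Pi|w_1|^2+\rho^*$ and $J=\Pi V[w_1,\bar w_1]+J^*$ such that, uniformly in $\Lambda$,
$$\|\rho^*\|_{L^\infty_tL^1_x}\lesssim\Lambda^4\mathcal E^3,\qquad\|e\|_1\lesssim\Lambda^4X^2,\qquad|\rho^*|+|J^*|\preceq\Lambda^2(Sw_1)WU+\Lambda^4W^2U^2 .$$

*Proof.* **Step 1: a corrected Riemann invariant.** Let $c=\sqrt{1+F'(u)}=1+au+O(u^2)$, and put
$$r=iu_t+cDu,\qquad R=D^{N-1}r,\qquad Z=D^{N-1}u .$$
Since $iu_t=\frac12\omega(D)(\psi-\bar\psi)$, these are expressions with real symbols. Their classes are $(1,0)$, $(N,0)$ and $(N-1,0)$. Equation (KG) reads
$$i\partial_tr-D(cr)=u,\qquad i\partial_tu+cDu=r. \tag{7.2}$$

Let $\mathcal V=(c-1)D+\frac12(Dc)$ and $\mathcal D=i\partial_t-D-\mathcal V$. Call an expression *negligible* if it has real symbols, has no linear part, has class $(N,5)$, and its quadratic part has class $(N-1,5)$. Write $\equiv$ for equality modulo negligible expressions. By (7.2),
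$$\mathcal DR=Z+\sum_{j=1}^N\binom Nj(D^jc)(D^{N-j}r)-\tfrac12(Dc)R\equiv Z+(N-\tfrac12)a(Du)R+a\,r\,DZ,$$
because the terms with $2\le j\le N-1$ have class $(N-1,2)$.

Next, $\mathcal D(ff')=f\,\mathcal Df'+f'\,\mathcal D'f$, where $\mathcal D'=i\partial_t-cD$. By (7.2),
$$\mathcal D'u=r-2cDu,\qquad\mathcal D'Dr=Du+2(Dc)Dr+(D^2c)r,$$
$$\mathcal Dr=u+\tfrac12(Dc)r,\qquad \mathcal D'Z=R-D^{N-1}(cDu)-cDZ .$$
Hence, by (R1),
$$\mathcal D\big((Dr)R\big)\equiv(Du)R,\qquad\mathcal D(uR)\equiv(r-2Du)R,\qquad\mathcal D(rZ)\equiv r(R-2DZ).$$
Therefore
$$R^\sharp=R-(N+\tfrac12)a(Dr)R-\tfrac a2uR+\tfrac a2rZ$$
satisfies $\mathcal DR^\sharp\equiv Z$. It has class $(N,2)$.

**Step 2: diagonalization.** Let $\mathcal P=L-\mathcal V=\mathcal D-\omega_-$, where $\omega_-=\omega(D)-D$. Put $w_0=Q(R^\sharp+\omega_-Z)$. Its linear part is $w_1$.

Let $R_1=i\partial_tZ+DZ$ be the linear part of $R$. Using $\omega_-(\omega(D)+D)=1$, we get
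$$\mathcal Pw_0=Q(\mathcal DR^\sharp-Z)-[\mathcal V,Q]R^\sharp-\omega_-Q(R^\sharp-R_1)-\mathcal V\omega_-QZ .$$
The first term is negligible by Step 1. The last two are negligible by (R1) and (R2), since $\omega_-Q$ has symbol $\mathcal O(\langle\xi\rangle^{-1})$.

The commutator is a bilinear form in $(c-1,R^\sharp)$. With $\zeta,\eta$ the respective frequencies, its symbol is
$$(\eta+\zeta/2)\big(q(\eta/\Lambda)-q((\eta+\zeta)/\Lambda)\big).$$
On its support $\langle\eta\rangle\lesssim\Lambda\langle\zeta\rangle$, so it is $\mathcal O(\Lambda^2\langle\zeta\rangle^2\langle\eta\rangle^{-1})$. As in (R1) and (R2), the commutator is $\Lambda^2$ times an expression of class $(N-1,5)$.

Thus $\Lambda^{-2}\mathcal Pw_0$ is negligible. Because of the factor $Q$, both $w_0$ and $\mathcal Pw_0$ are high.

**Step 3: lower-order normal forms.** In this step all class bounds carry the constant $\Lambda^2$. Rule (R3) also holds for $\mathcal P$, since $\mathcal V$ raises the degree and maps class $(d,\mu)$ to class $(d+1,\mu)$.

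Remove the quadratic part of $\mathcal Pw_0$ by a correction $B_2'$ of class $(N-1,6)$, using Lemma 3. Then $\mathcal P(w_0-B_2')$ has degree at least $3$ and class $(N,6)$. Next remove $\vartheta$ times its nonresonant cubic part by a correction $B_3'$. This has class $(N,7)$. It also has class $(N-1,8)$, because $\lambda_1\approx\lambda_2$ on $\operatorname{supp}\vartheta$.

With $w=w_0-B_2'-B_3'$ we obtain
$$\mathcal Pw=\kappa'[\psi,\bar\psi,\psi]+g' .$$
Here $w$ and $\mathcal Pw$ are high and have class $(N,8)$. The symbol $\kappa'=\mathcal O(\Lambda^2\lambda_1^{N+6})$ is real and supported in $\operatorname{supp}\vartheta$. The expression $g'$ has degree at least $3$, and its cubic part carries the factor $1-\vartheta$.

**Step 4: the current.** Since $c$ is real,
$$\partial_t|w|^2+\partial_x\big(V[w,\bar w]+(c-1)|w|^2\big)=2\operatorname{Im}(\bar w\,\mathcal Pw).$$
Apply $\Pi$. The right side becomes $\Lambda^4$ times a sum of high densities of degree at least $4$. Lemma 5(d) applies to all of them except
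$$2\Pi\operatorname{Im}\big(\bar w_1\,\kappa'[\psi,\bar\psi,\psi]\big)=-is[\psi,\bar\psi,\psi,\bar\psi].$$
This $s$ is as in Lemma 4, with $\beta_1=\varpi(\xi-\eta)q_1(\eta)$ and $\beta_2=\varpi(\xi-\eta)q_1(\xi)$, where $q_1$ is the real symbol of $w_1$. We have $s=\mathcal O(\Lambda^2\lambda_1^{2N+6})$, and $\xi_1\ge10$ on its support.

Cancel this term by adding $s^\rho[\psi,\bar\psi,\psi,\bar\psi]$ to the density and $s^J[\psi,\bar\psi,\psi,\bar\psi]$ to the flux. These corrections are $\Lambda^2$ times high densities. The new error terms come from inserting $L\psi$ into one slot of $s^\rho$. They are high and have degree at least $5$. Their symbols are $\mathcal O(\Lambda^2\lambda_3^{2N+10})$, because the three other inputs have frequencies comparable to that of the slot. So Lemma 5(d) applies to them as well. This proves the bound on $e$.

The $L^1_x$ bound on $\rho^*$ follows from Lemma 5(c). By Lemma 5(b),
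$$S(w-w_1)+S((c-1)w)\preceq\Lambda^2WU .$$
Together with (7.1), and Lemma 5(c) for the two quartic corrections, this gives the pointwise bound. ∎

The symmetry $x\mapsto-x$ of (KG) gives the same result for negative frequencies.

## 8. Proof of Theorem 2

### The bilinear norm

Put $\mathcal R=\mathcal E^4+\mathcal EX^2+\mathcal T^2$. We claim that, for every $F$,
$$\mathcal B^2\lesssim\mathcal R. \tag{8.1}$$
Fix $l$. Write $\phi_l=P_l\phi$, and let $\Lambda=K\langle l\rangle$ with $K\ge20$ to be chosen.

*The range $|k|\ge3\Lambda$.* By symmetry it suffices to treat $k\ge3\Lambda$. Put $Y=\sup_h\|(Sw_1)\phi_l^h\|<\infty$. By (4.3), $Y\lesssim\sup_h\|w_1\phi_l^h\|$.

We have $1-\omega'\gtrsim\langle\xi\rangle^{-2}$ and $\omega''=\mathcal O(\langle\xi\rangle^{-3})$. So $1/(1-V)=\mathcal O(\langle l\rangle^2)$ near $(l,l)$. Let
$$\beta(\xi,\eta)=\frac{\chi_l(\xi)\chi_l(\eta)}{1-V(\xi,\eta)} .$$
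By (4.2) and Lemma 5(a),
$$|\beta[\phi,\bar\phi]|+|(V\beta)[\phi,\bar\phi]|\preceq\langle l\rangle^2|\phi_l||\phi_l|,\qquad|\rho_\beta^*|+|J_\beta^*|\preceq\langle l\rangle^{-28}U^4,$$
$$|\phi_l|\preceq\langle l\rangle^{-18}U,\qquad|\phi_l-\psi_l|\preceq\langle l\rangle^{-18}U^2 .$$

Apply (6.1) to the current of Proposition 10 and the $h$-translate of the current of $\beta$. The terms with no starred factor give
$$\|w_1\phi_l^h\|^2-\iint\Pi(1-V)[w_1,\bar w_1]\cdot\beta[\phi,\bar\phi]^h .$$
Since $1-V=\mathcal O(\Lambda^{-2})$ on $[\Lambda-1,\infty)^2$, (7.1) bounds the last integral by $CK^{-2}Y^2$, with $C$ independent of $K$. Estimate the starred terms by the bounds above, Proposition 10, and $Sw_1\preceq W$. Taking the supremum over $h$ gives
$$Y^2\le CK^{-2}Y^2+C_K\Big(\langle l\rangle^{-14}Y\mathcal T+\langle l\rangle^{-24}\mathcal T^2+\langle l\rangle^{16-2N}(\mathcal E^4+\mathcal E^2X^2)\Big).$$
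Fix $K$ large. Then $Y^2\lesssim\langle l\rangle^{-24}\mathcal R$. Since $Q=1$ at frequencies above $2\Lambda$,
$$\sum_{k\ge3\Lambda}\langle k\rangle^{2N}\|\psi_k\psi_l^h\|^2\lesssim\sup_{h'}\|(Sw_1)\psi_l^{h'}\|^2\lesssim Y^2+\langle l\rangle^{-36}\mathcal T^2\lesssim\langle l\rangle^{-24}\mathcal R .$$
The derivative in the definition of $\mathcal B$ costs at most a factor $C\langle k-l\rangle$, so this is the required bound.

*The range $|k|<3\Lambda$.* Use Proposition 9 with $\alpha=\chi_k$ and $\alpha'=\chi_l$. Take $\Gamma=\frac12\xi_5\xi_6(H\chi_k^2\chi_l^2)(\xi_5)$, multiplied by a cutoff to $[l-1,l+1]^6$. This vanishes unless $|k-l|\le2\delta$. By (4.2) and (4.4), its integrals are $O(\langle l\rangle^{-2N-82}\mathcal T^2)$. Hence
$$\|\partial_x(\phi_k\overline{\phi_l^h})\|^2\lesssim\langle k\rangle^{-2N}\langle l\rangle^{-24}\mathcal R .$$

The difference $\partial_x(\phi_k\overline{\phi_l^h}-\psi_k\overline{\psi_l^h})$ has degree at least $3$. Its symbols vanish at the origin, are $\mathcal O(\langle l\rangle\prod\lambda_j^2)$, and are supported where $\lambda_1\gtrsim\langle l\rangle$ and $\lambda_2\gtrsim\langle k\rangle$. By Lemma 5(b), its $L^2$ norm is
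$$\lesssim\langle l\rangle^{3-N}\langle k\rangle^{-18}\mathcal T\lesssim\langle k\rangle^{-N}\langle l\rangle^{-15}\mathcal T .$$
Since $\sum_k\langle k-l\rangle^{-2}\lesssim1$, this proves (8.1).

### The trilinear norm

We claim that if $b>0$ or $|I|\le\mathcal E^{-6}$, then
$$\mathcal T^2\lesssim\mathcal R':=\mathcal E^4+\mathcal EX^2+\mathcal E^{4/3}X^{4/3}. \tag{8.2}$$
Put $T_l=\sup_h\|W|\psi_l^h|^2\|^2$. Since $U\preceq\sum_l\langle l\rangle^{22}|\psi_l|$, Minkowski's inequality gives
$$\mathcal T^{1/2}=\sup_h\|W^{1/2}U^h\|_{L^4_{t,x}}\lesssim\sum_l\langle l\rangle^{22}T_l^{1/4}.$$
As $N\ge120$, it suffices to prove $T_l\lesssim\langle l\rangle^{24-N}\mathcal R'$. By almost orthogonality and (4.2),
$$T_l\lesssim\sup_h\sum_k\langle k\rangle^{2N-2}\big\|\partial_x\psi_k\,|\psi_l^h|^2\big\|^2 .$$
By (4.1) and (4.4), the separated indices contribute $O(\langle l\rangle^{-2N}\mathcal E^2\mathcal B^2)$. It remains to treat $|k-l|\le2\delta$.

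*Suppose $b>0$.* Then $H\ge3b/8$ and $H^{-1/2}=\mathcal O(1)$. Use Proposition 9 with $\alpha=\chi_kH^{-1/2}$, $\alpha'=\chi_l^2$, and
$$\Gamma=\tfrac12\,\chi_l(\xi_1)\chi_l(\xi_2)\chi_l(\xi_3)\chi_l(\xi_4)\;\xi_5\chi_k(\xi_5)\;\xi_6\chi_k(\xi_6).$$
All three terms on the left of that proposition are nonnegative, and one of them is $\frac12\|\partial_x\psi_k|\psi_l^h|^2\|^2$. This gives the required bound.

*Suppose $|I|\le\mathcal E^{-6}$.* Apply the Gagliardo–Nirenberg inequality $\|f\|_{L^3}^3\lesssim\|f\|_{L^1}^{5/3}\|f'\|_{L^2}^{4/3}$ to $f=|\psi_l|^2$, and then Hölder's inequality in time. This gives
$$\|\psi_l\|_{L^6_{t,x}}^6\lesssim\langle l\rangle^{-14N/3}|I|^{1/3}\mathcal E^{10/3}\mathcal B^{4/3}\lesssim\langle l\rangle^{-14N/3}\mathcal R' .$$
The same holds for $\psi_k$. Hölder's and Bernstein's inequalities give the required bound. This proves (8.2).

Combining (8.1) and (8.2) gives $X^2\lesssim\mathcal E^4+\mathcal EX^2+\mathcal E^{4/3}X^{4/3}$. Since $X<\infty$ and $\mathcal E$ is small, Young's inequality yields
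$$X\lesssim\mathcal E^2\qquad\text{if $b>0$ or $|I|\le\mathcal E^{-6}$.} \tag{8.3}$$

### The energy

Let $\rho^\pm$ be the densities of Proposition 10 for positive and negative frequencies, with $\Lambda=20$. Put
$$\mathbf E(t)=\int\Big(\rho^++\rho^-+\sum_{|k|\le50}\rho_{\chi_k\otimes\chi_k}\Big)dx .$$
This depends only on $\psi(t)$. Its quadratic part is comparable to $\|\psi(t)\|_{H^N}^2$, and the rest is $O(\mathcal E^3)$ by Lemma 5(c). By Propositions 8 and 10, $\mathbf E$ changes by $O(X^2)$ on $I$.

Suppose $\|\psi(t)\|_{H^N}\le\mathcal E$ on $[0,T]$. If $b>0$, apply (8.3) on $[0,T]$ to get
$$\sup_{[0,T]}\|\psi(t)\|_{H^N}^2\lesssim\epsilon^2+\mathcal E^3 .$$
For general $F$, divide $[0,T]$ into at most $1+T\mathcal E^6$ intervals of length at most $\mathcal E^{-6}$. On each one $\mathbf E$ changes by $O(\mathcal E^4)$, so
$$\sup_{[0,T]}\|\psi(t)\|_{H^N}^2\lesssim\epsilon^2+\mathcal E^3+T\mathcal E^{10}.$$

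Take $\mathcal E=C_1\epsilon$ with $C_1$ large, and then take $\epsilon_0$ and $c_0$ small. The bound improves to $\mathcal E/2$, for every $T$ if $b>0$, and for $T\le c_0\epsilon^{-8}$ in general. A continuity argument, the local theory and time reversal give the existence statements and the Sobolev bounds.

### Decay

Let $b>0$. Sobolev embedding on unit intervals gives $|u|\lesssim U$ and $|u_x|\lesssim W$. Also $\|u\|_{L^\infty_x}^4\le4\|u\|_{L^2_x}\|u^2u_x\|_{L^2_x}$. By (8.3),
$$\int_I\|u(t)\|_{L^\infty}^8\,dt\lesssim\epsilon^2\mathcal T^2\lesssim\epsilon^6,$$
uniformly in $I$. This passes to $H^N$ solutions by approximation. Since $u_t$ is bounded, it follows that $\|u(t)\|_{L^\infty}\to0$. Since $u_{tt}$ is bounded, interpolation in time gives $\|u_t(t)\|_{L^\infty}\to0$. ∎
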